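\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Static tomography of residually stressed zones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an elastic body with unknown smooth Lam\'e parameters and an unknown smooth residual stress, which need not be small. We prove that static measurements on an arbitrary open part of the boundary determine the stress-free region adjacent to this part, as well as the Lam\'e parameters in that region. In particular, a residual stress can never be imitated by an inhomogeneity of an unstressed isotropic material. The proof continues a mixed Green matrix toward the diagonal and reduces the problem to an overdetermined system of finite type.
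\end{abstract}

\maketitle

\section{Introduction}

Welding, quenching and forming leave an elastic body stressed after all loads have been removed. Such a residual stress is a symmetric tensor field $R$ on the domain $M\subset\R^3$ filled by the body, and
\begin{equation}\label{eq}
\dv R=0\quad\text{in }M,\qquad RN=0\quad\text{on }\partial M,
\end{equation}
where $N$ is the unit normal. One wants to learn, without cutting the body, whether such a stress is present and where. The stress is seen only through its influence on the elastic response, and this response also depends on the moduli of the material. The static inverse problem goes back to Hoger \cite{Ho}; Robertson studied determination at the boundary \cite{Ro1} and a linearized problem \cite{Ro2}. Wave measurements were used in \cite{HU}, \cite{Ra}. Sharafutdinov and Wang \cite{SW} reduced the recovery of a small stress in a known material to tensor tomography. They also raised the nonlinear problem in which the material parameters are unknown.

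In this paper the material parameters are unknown, the stress has finite size, and the measurements are static. The stress increment caused by a displacement $u$ with strain tensor $\eps$ is
\begin{equation}\label{law}
\sigma=\lambda(\tr\eps)I+2\mu\eps+\nabla u\cdot R,\qquad (\nabla u\cdot R)_{jk}=\partial_lu_j\,R_{lk},
\end{equation}
and the equation of equilibrium is
\begin{equation}\label{L}
Lu:=\dv\sigma=0.
\end{equation}
This is the model of \cite{HU}, \cite{Ra}, \cite{Ro1}. It is Man's model \cite{Man} with $\nu_3=\nu_4=0$ in the notation of \cite{SW}. The parameters $\nu_1,\nu_2$ may be arbitrary and unknown, since they only modify the functions $\lambda$ and $\mu$.

Our result is Theorem \ref{main}. Suppose that displacements are applied, and tractions are measured, on a nonempty open set $\Gamma\subset\partial M$. \emph{These data determine the components of $\overline M\setminus\supp R$ that meet $\Gamma$, and determine $\lambda$ and $\mu$ on these components.} In particular, \emph{if one of two bodies with the same data is unstressed, then the bodies coincide.} No smallness, analyticity, sign condition or convexity is assumed, and the stress may set in with an arbitrarily flat profile. Two questions are left open: the values of $R$ inside the stressed zone are not recovered, and the terms with $\nu_3,\nu_4$ are not treated.

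To our knowledge, this is the first global uniqueness result for the static problem with a general smooth residual stress. Even if both bodies are known to be unstressed, uniqueness was available for a long time only under restrictions such as smallness of $\nabla\mu$ \cite{ER}, \cite{NU}. That case was settled in 2026 for measurements on the whole boundary \cite{DD}, \cite{O2}. It is contained in Theorem \ref{main} and is not used in the proof.

Our method comes from the recent solution of the anisotropic Calder\'on problem \cite{O1} and from its simplification by C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU}. We borrow from these papers the mixed Green kernel, its continuation from a cross, the shrinking radii, and the point of contact argument. The negatively curved metric and the two multipliers in Lemma \ref{mult} are taken from \cite{CFKU}. The operators considered there have a scalar principal part. System \eqref{L} instead carries two metrics, which are in general not conformal, and its components are coupled through second derivatives. We absorb this coupling by using two different weights. We also replace the moment identities in harmonic coordinates by a system of finite type, for which a crude polynomial bound on the kernel suffices.

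Section 2 contains the continuation results for \eqref{L}. In Section 3 we state the theorem and reduce it to a local problem, which is solved in Section 4. All coefficients are real and smooth, and we write $|j^ku|=\sum_{|\alpha|\le k}|\partial^\alpha u|$ and $\kappa=\lambda+\mu$.

\section{Continuation of solutions in the presence of residual stress}

In this section we work on a bounded open set where $\mu,\kappa>0$, and constants may depend on $C^2$ bounds for $\mu^{\pm1},\kappa^{\pm1}$. Put
$$
p=\dv u,\qquad P=\Delta+\mu^{-1}R_{kl}\partial_k\partial_l,\qquad Q=\Delta+(\lambda+2\mu)^{-1}R_{kl}\partial_k\partial_l .
$$
Since $\dv R=0$, we have $Lu=\mu Pu+\kappa\nabla p+p\nabla\lambda+2\eps\nabla\mu$. Take the divergence, use $2\dv\eps=\Delta u+\nabla p$, and express $\Delta u$ through $Pu$. This gives
\begin{equation}\label{red}
\begin{aligned}
|Pu|&\le C\big(|\nabla u|+|\nabla p|+|Lu|\big),\\
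|Qp|&\le C\big(|\nabla u|+|\nabla p|+|j^1Lu|+|j^1R|\,|\nabla^2u|\big).
\end{aligned}
\end{equation}

For a metric $g$ and a function $\phi$ without critical points, let $\mathcal H_g(\phi)$ be the minimum of the traces of $\Hess_g\phi$ over the two-planes containing $\nabla_g\phi$. We omit the subscript for the Euclidean metric. The formula for the conformal change of a Hessian shows that
\begin{equation}\label{conf}
\mathcal H_{f^{-2}g}(\phi)=f^2\,\mathcal H_g(\phi).
\end{equation}

\begin{lem}\label{carl}
There is a constant $C_0$ with the following property. If $\nabla\phi\ne0$ on a compact set $D$ and
\begin{equation}\label{adm}
\min_D\mathcal H(\phi)>C_0\max_D|j^1R|\,\max_D\big(|\nabla\phi|+|\nabla^2\phi|\big),
\end{equation}
then $\|e^{\tau\phi}u\|_{L^2}\le C\|e^{\tau\phi}j^1Lu\|_{L^2}$ for all smooth $u$ supported in $D$ and all large $\tau$, with $C$ independent of $u,\tau$.
\end{lem}

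\begin{proof}
Let $a$ be the left-hand side of \eqref{adm}, let $b=\max_D|\nabla\phi|$, and let $\|\cdot\|$ be the $L^2$ norm with the factor $e^{\tau\phi}$. For large $C_0$, condition \eqref{adm} implies that $|j^1R|$ is small and that $\mathcal H_g(\phi)\ge a/2$ for the metrics defined by $P$ and $Q$. The classical Carleman estimate \cite[Section 28.2]{H} gives
$$
\sqrt{\tau a}\,\big(\|\nabla v\|+\tau\|\,|\nabla\phi|v\|\big)\le C\|Pv\|
$$
for large $\tau$, and the same for $Q$. Here $C$ is absolute. Indeed, the commutator of the symmetric and skew parts of the conjugated operator has symbol at least $4\tau^3|\nabla\phi|_g^2\mathcal H_g(\phi)$ on the characteristic set, and one applies G\aa rding's inequality. Two integrations by parts also give $\|\nabla^2v\|\le C(\|Pv\|+\tau b\|\nabla v\|)$. Hence, by \eqref{red}, the quantity $E=\|\nabla u\|+\|\nabla p\|$ satisfies
\begin{gather*}
\sqrt{\tau a}\,E\le C\big(E+\|j^1Lu\|+\max|j^1R|\,\|\nabla^2u\|\big),\\
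\|\nabla^2u\|\le C\big(1+b\sqrt{\tau/a}\big)\big(E+\|Lu\|\big).
\end{gather*}
Since $b\max|j^1R|<a/C_0$, we obtain $E\le C\|j^1Lu\|$ for large $C_0$ and $\tau$. Finally, $\|u\|\le C\|Pu\|\le C(E+\|Lu\|)$.
\end{proof}

Let $Lu=0$ in $U$, let $A\Subset U$ be open, and let $\chi\in C_0^\infty(U)$ be supported in $D$. Suppose that $\supp\nabla\chi$ is the union of a compact subset of $A\cap\{\phi\le\phi_+\}$ and a compact subset of $\{\phi\le\phi_-\}$. Apply the lemma to $\chi u$ and optimize in $\tau$. For $U'\subset\{\chi=1,\ \phi\ge\phi_0\}$, where $\phi_-<\phi_0<\phi_+$, we get
\begin{equation}\label{two}
\|u\|_{L^2(U')}\le C\|u\|_{L^2(A)}^\theta\|u\|_{L^2(U)}^{1-\theta},\qquad \theta=\frac{\phi_0-\phi_-}{\phi_+-\phi_-}.
\end{equation}
For $\phi=|x-x_0|^{-1}$ we have $\mathcal H(\phi)=|x-x_0|^{-3}$. Therefore, if $|j^1R|$ is small, \eqref{two} yields three-ball inequalities whose exponents depend only on the radii. In particular, unique continuation from open sets holds. We assume this smallness for the rest of the section.

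Let $L_1,L_2$ be two operators of the form \eqref{L}. A smooth $3\times3$ matrix $F(x,y)$ is called a \emph{joint solution} if its columns are annihilated by $L_1$ in $x$ and its rows are annihilated by $L_2$ in $y$. Interior estimates and unique continuation hold for joint solutions, as one sees by treating one variable at a time.

\begin{lem}\label{cross}
Let $U,V$ be connected open sets, and let $A\Subset U$, $B\Subset V$ be nonempty and open. Assume that inequality \eqref{two} holds for $L_1$ and $(A,U',U)$ with an exponent $\theta$, and for $L_2$ and $(B,V',V)$ with an exponent $\theta'$, where $U',V'$ are open and $\theta+\theta'>1$. Then every bounded joint solution $F$ on $(A\times V)\cup(U\times B)$ extends to $U'\times V'$ as a joint solution.
\end{lem}

\begin{proof}
Restriction to $L^2(A)$ is injective on the space of solutions of $L_1u=0$ in $L^2(U)$. By interior regularity, its singular values $s_i$ decay faster than any power of $i$. Let $u_i$ be the corresponding orthonormal basis, so that the $u_i$ are also orthogonal in $L^2(A)$, with norms $s_i$. The rows
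$$
v_i(y)=s_i^{-2}\int_Au_i(x)^TF(x,y)\,dx
$$
are annihilated by $L_2$, and $\|v_i\|_{L^2(V)}\le C/s_i$. For $y\in B$ they are the Fourier coefficients of $F(\cdot,y)$ in $L^2(U)$, so $\|v_i\|_{L^2(B)}\le C$. Thus the terms of $\sum u_i(x)v_i(y)$ have norms $O(s_i^{\theta+\theta'-1})$ in $L^2(U'\times V')$, and the series converges there to a joint solution. On $U\times B$ it converges to $F$. On $A\times V$ it converges, by orthogonality, to a joint solution that equals $F$ on $A\times B$, and hence on $A\times V$.
\end{proof}

\begin{prop}\label{ext}
Let $\phi$ vanish at $x_*$, have a nonzero gradient there, and satisfy \eqref{adm} for $L_1$ and $D=\{x_*\}$. Let $\phi'$ have the same properties for $L_2$ and $y_*$. Then a joint solution given near $(x_*,y_*)$ on the side $\phi(x)+\phi'(y)>0$ extends to a neighborhood of $(x_*,y_*)$.
\end{prop}

\begin{proof}
Choose coordinates $\xi=(\xi',\xi_3)$ centered at $x_*$ with $\xi_3=\phi$. For small $a>0$, the weight $\xi_3-a|\xi|^2$ satisfies \eqref{adm} on $|\xi|\le5a$. For $\delta\ll a^3$ put
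\begin{align*}
U&=\{|\xi'|<4a,\ -\delta<\xi_3<2\delta\},\\
A&=\{|\xi'|<3a,\ \delta+\delta^3<\xi_3<3\delta/2\},\\
U'&=\{|\xi'|<\delta^2,\ -\delta^3<\xi_3<\delta+2\delta^3\}.
\end{align*}
Take $\chi$ equal to one on $\{|\xi'|\le a,\ -\delta+2\delta^3\le\xi_3\le\delta+3\delta^3\}$ and supported in $\{|\xi'|\le2a,\ -\delta+\delta^3\le\xi_3\le\delta+4\delta^3\}$. Then \eqref{two} applies with $\phi_\pm=\pm\delta-a\delta^2+O(\delta^3)$ and $\phi_0=O(\delta^3)$. Hence $\theta=\frac12+\frac12a\delta+O(\delta^2)>\frac12$.

Define $V,B,V'$ in the same way near $y_*$, with the same $a$ and $\delta$. The closures of $A\times V$ and $U\times B$ lie in $\{\phi+\phi'>0\}$, so Lemma \ref{cross} gives a joint solution on $U'\times V'$. It agrees with the given one on the connected set $(U'\times V')\cap\{\phi+\phi'>0\}$.
\end{proof}

\section{The inverse problem for static measurements}

Let $M\subset\R^3$ be a bounded connected domain with smooth boundary. A \emph{body} is a triple $b=(\lambda,\mu,R)$, smooth on $\overline M$, such that $\mu>0$, $\lambda+\mu>0$, equations \eqref{eq} hold, and the form
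$$
\mathcal E_b(u,v)=\int_M\big(\lambda\dv u\dv v+2\mu\,\eps(u):\eps(v)+R_{kl}\,\partial_ku\cdot\partial_lv\big)\,dx
$$
is coercive on $H^1_0(M;\R^3)$. The last condition says that the clamped body is stable. It implies that $\mu I+R$ is positive definite.

Let $u_f$ be the solution of \eqref{L} with boundary value $f$. For a nonempty open set $\Gamma\subset\partial M$, our data are the local Dirichlet-to-Neumann map
$$
\langle\Lambda^\Gamma f,g\rangle=\mathcal E_b(u_f,u_g)=\int_\Gamma\sigma(u_f)N\cdot g\,dS,\qquad f,g\in C_0^\infty(\Gamma;\R^3).
$$
The \emph{accessible stress-free region} $O$ is the union of those connected components of $\overline M\setminus\supp R$ that meet $\Gamma$.

\begin{thm}\label{main}
Let $b_j=(\lambda_j,\mu_j,R_j)$, $j=1,2$, be two bodies with $\Lambda_1^\Gamma=\Lambda_2^\Gamma$. Then $O_1=O_2$, and $\lambda_1=\lambda_2$, $\mu_1=\mu_2$ on this set. In particular, if $R_1=0$, then $R_2=0$, $\lambda_1=\lambda_2$ and $\mu_1=\mu_2$ on $\overline M$.
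\end{thm}

We need two statements for the proof. The first uses the usual method of boundary determination, compare \cite{NU2}, \cite{Ro1}.

\begin{lem}\label{bd}
Under the hypothesis of Theorem \ref{main}, $b_2-b_1$ vanishes to infinite order on $\Gamma\cap O_1$.
\end{lem}

\begin{proof}
The Dirichlet-to-Neumann map is a pseudodifferential operator. Its principal symbol $Z$ is the displacement-to-traction matrix of the half-space problem with frozen coefficients. Let the half-space be $x_3>0$ and the tangential frequency be $e_1$. Since $Re_3=0$, the stress $R$ does not enter the traction. Put
$$
a=(1+R_{11}/\mu)^{1/2},\qquad a'=(1+R_{11}/(\lambda+2\mu))^{1/2}.
$$
If $R_{11}\ne0$, the decaying solutions are spanned by
$$
e_2\,e^{ix_1-ax_3},\qquad (a,0,i)\,e^{ix_1-ax_3},\qquad (i,0,-a')\,e^{ix_1-a'x_3}.
$$
Computing their tractions, we find
$$
Z_{22}=\mu a,\qquad Z_{11}=\frac{a'R_{11}}{aa'-1},\qquad Z_{33}=\frac{aR_{11}}{aa'-1}.
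$$
Thus $Z_{11}\ne Z_{33}$, because $\kappa\neq0$. If $R_{11}=0$, passage to the limit gives $Z_{22}=\mu$ and $Z_{11}=Z_{33}=2\mu(\lambda+2\mu)/(\lambda+3\mu)$. Since the tangential direction is arbitrary, $b_1=b_2$ on $\Gamma\cap O_1$.

Suppose next that $b_2-b_1=x_3^n(\dot\lambda,\dot\mu,\dot R)+O(x_3^{n+1})$ near a point of $\Gamma\cap O_1$, where $x_3$ is the distance to the boundary and $n\ge1$. The equation $\dv R_2=0$ gives $\dot Re_3=0$. We have
$$
\langle(\Lambda_2^\Gamma-\Lambda_1^\Gamma)f,g\rangle=\mathcal E_{b_2-b_1}\big(u_f^{(2)},u_g^{(1)}\big).
$$
By the calculus of Poisson operators \cite{B}, the right-hand side defines locally an operator of order $1-n$. Its principal symbol is the form
$$
\int_0^\infty x_3^n\big(\dot\lambda|\dv u|^2+2\dot\mu|\eps(u)|^2+\dot R_{11}|u|^2\big)\,dx_3
$$
on the decaying solutions of the frozen Lam\'e system. This form vanishes. The solutions $e_2e^{ix_1-x_3}$ and $\nabla e^{ix_1-x_3}$ give $2\dot\mu+\dot R_{11}=0$ and $4\dot\mu+\dot R_{11}=0$. Hence $\dot\mu=0$ and $\dot R=0$. A third independent solution has nonzero divergence, so $\dot\lambda=0$. Induction on $n$ finishes the proof.
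\end{proof}

Let $G_j$ be the Dirichlet Green matrix of $L_j$ in a domain where the corresponding form is coercive. Thus $L_jG_j(\cdot,y)=\delta_yI$ and $G_j(x,y)^T=G_j(y,x)$. The following statement is proved in Section 4.

\begin{prop}\label{loc}
Let $W$ be an open ball with closure in this domain, and let $x_0\in\partial W$. Assume that $b_1=b_2$ on $W$, that $G_1=G_2$ on $W\times W$, and that $R_1=0$ near $x_0$. Then $b_1=b_2$ near $x_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $O$ be a component of $O_1$. Push a small disc, compactly contained in $\Gamma\cap O$, slightly outward. We obtain a smooth domain $\tilde M$ with a connected cap $E=\tilde M\setminus\overline M$. By Lemma \ref{bd}, both triples extend smoothly to $\tilde M$ so that they agree on $E$ and $R_j=0$ there. If the deformation is $C^1$-small, both forms remain coercive.

Let $u\in H^1_0(\tilde M)$ satisfy $L_1u=f\in C_0^\infty(E)$. Its trace on $\partial M$ is supported in $\Gamma$. Replace $u$ in $M$ by the solution for $L_2$ with the same trace. Since $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, the new function solves $L_2u=f$ in $\tilde M$. Hence $G_1=G_2$ on $E\times E$.

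The open set $\tilde O=(O\cap\tilde M)\cup E$ is connected. Let $O'$ be the component, containing $E$, of the interior of $\tilde O\cap\{b_1=b_2\}$. Unique continuation for the Lam\'e system gives $G_1=G_2$ on $O'\times O'$. If $O'\ne\tilde O$, there is a ball $W\subset O'$ with $\overline W\subset\tilde O$ whose boundary contains a point $x_0\notin O'$. This contradicts Proposition \ref{loc}. Therefore $b_1=b_2$ on $O$, and $O\subset O_2$. It remains to interchange the two bodies.
\end{proof}

\section{The local inverse problem}

We now prove Proposition \ref{loc}. Replace $W$ by an inner ball of small radius $\varrho$ tangent to it at $x_0$. After a similarity transformation,
$$
W=\{|x|<1\},\qquad x_0=e_3,\qquad R_1=0\quad\text{for }|x|\le4 .
$$
As $\varrho\to0$, the coefficients of $L_1$ and $L_2$ converge in $C^\infty(\{|x|\le4\})$ to those of one Lam\'e operator $L_0$ with constant coefficients. The constants below are chosen in the order
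$$
\gamma,\ n,\ m,\ c_0,\ r_0,\ c_1,\ \varrho,\ t_*,\ s_1,\ t .
$$

\subsection{A system of finite type}

Call a matrix differential operator \emph{reduced} if it has the form $\sum_{\alpha_3\le1}\theta_\alpha\partial^\alpha$. The coefficient of $\partial_3^2$ in $L_1$ is invertible. Hence every differential operator is congruent to a unique reduced one modulo operators of the form $SL_1$. For any triple $\dot b=(\dot\lambda,\dot\mu,\dot R)$ with $\dot R$ symmetric, let $L_{\dot b}$ be the operator defined by \eqref{law}, \eqref{L}. Put $k=1003$. We consider the following linear system for $\dot b$ and a reduced operator $\Theta=\sum\theta_\alpha\partial^\alpha$ of order $k$:
\begin{equation}\label{sys}
L_2\Theta+L_{\dot b}\equiv\sum_{|\alpha|\le k+2,\ \alpha_3\le1}g_\alpha\partial^\alpha\pmod{L_1},\qquad\theta_0=0,\qquad\dv\dot R=0 .
\end{equation}
Assign the weight $|\beta|-|\alpha|$ to $\partial^\beta\theta_\alpha$ and the weight $|\beta|$ to $\partial^\beta\dot b$. The equation with right-hand side $g_\alpha$ involves only derivatives of weight at most $2-|\alpha|$. If $L_1=L_2=L_0$, it has constant coefficients and is homogeneous of this weight.

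\begin{lem}\label{ft}
There is $n\ge3$, depending only on $L_0$, with the following property for small $\varrho$. If $(\Theta,\dot b)$ solves \eqref{sys}, then the vector $\Xi$ of all its derivatives of weight less than $n$ satisfies
$$
|\nabla\Xi|\le C\big(|\Xi|+|j^{n+k}g|\big).
$$
\end{lem}

\begin{proof}
First let $L_1=L_2=L_0$ and $g=0$. We claim that there is no nonzero solution proportional to $e^{\xi\cdot y}$ with $\xi\in\mathbb C^3\setminus0$. Write such a solution as $e^{\xi\cdot y}\theta(\partial)$, $e^{\xi\cdot y}(\dot\lambda,\dot\mu,\dot R)$, so that $\theta(0)=0$ and $\dot R\xi=0$. Dot products are bilinear, and $\zeta^2=\zeta\cdot\zeta$.

Apply \eqref{sys} to the solution $ae^{\zeta\cdot y}$ of $L_0u=0$, where $\zeta^2=a\cdot\zeta=0$. With $\eta=\zeta+\xi$ and $v=\theta(\zeta)a$, we obtain
\begin{equation}\label{a1}
\mu\eta^2v+\kappa(\eta\cdot v)\eta=-(\dot\mu\,\xi\cdot\zeta+\zeta\cdot\dot R\zeta)\,a-\dot\mu(\xi\cdot a)\zeta .
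\end{equation}
Multiplication by $\eta$ gives
\begin{equation}\label{a2}
(\mu+\kappa)\,\eta^2\,(\eta\cdot v)=-(\xi\cdot a)(2\dot\mu\,\xi\cdot\zeta+\zeta\cdot\dot R\zeta).
\end{equation}

Let $\xi^2\ne0$. Take $\zeta=\omega-\xi/2$ with $\omega\cdot\xi=0$ and $\omega^2=-\xi^2/4$. Then $\zeta^2=\eta^2=0$ and $\xi\cdot\zeta\ne0$. Equation \eqref{a2} with $a=\zeta$ gives $2\dot\mu\,\xi\cdot\zeta+\omega\cdot\dot R\omega=0$. For $a=\xi\times\zeta$ we have $a^2\ne0$, and multiplying \eqref{a1} by $a$ gives $\dot\mu\,\xi\cdot\zeta+\omega\cdot\dot R\omega=0$. Hence $\dot\mu=0$ and $\omega\cdot\dot R\omega=0$ for all such $\omega$. Together with $\dot R\xi=0$, this implies $\dot R=0$.

Let $\xi^2=0$. Fix $a$ with $a^2=0$ and $\xi\cdot a\ne0$, put $\zeta=za$, and let $z\to0$. Then $v=O(z)$, $\eta^2=2z\,\xi\cdot a$, and \eqref{a2} becomes
$$
2(\mu+\kappa)\,\eta\cdot v=-2\dot\mu\,\xi\cdot a-z\,a\cdot\dot Ra .
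$$
Hence $\dot\mu=0$. Now \eqref{a1} shows that $\eta\cdot v=O(z^2)$, so $a\cdot\dot Ra=0$. Thus $\dot R$ is a multiple of $I$, and $\dot R\xi=0$ gives $\dot R=0$.

In both cases it remains to find $\dot\lambda$ and $\theta$. For $\zeta\ne0$, $\zeta^2=0$, put
$$
u_\zeta=|\zeta|^{-2}\Big(\big(1+\tfrac{\kappa}{2\mu}\big)\bar\zeta-\tfrac{\kappa}{2\mu}(\bar\zeta\cdot y)\zeta\Big)e^{\zeta\cdot y}.
$$
Then $L_0u_\zeta=0$ and $\dv u_\zeta=e^{\zeta\cdot y}$. If $\eta^2\ne0$, the operator $L_0$ is injective on polynomial multiples of $e^{\eta\cdot y}$. Therefore \eqref{sys} gives
$$
(\mu+\kappa)\,\eta^2\,\theta(\partial)u_\zeta=-\dot\lambda\,\eta\,e^{\zeta\cdot y}.
$$
By continuity, this also holds at the points of the cone where $\eta^2=0$. Among them are points with $\zeta\ne0$ and $\eta\ne0$, so $\dot\lambda=0$. Now \eqref{sys} says that $L_0(\eta)\theta(\zeta)=S(\zeta)L_0(\zeta)$ for a polynomial matrix $S$. The denominators of $\theta(\zeta)L_0(\zeta)^{-1}=L_0(\eta)^{-1}S(\zeta)$ divide powers of both $\zeta^2$ and $\eta^2$, which are coprime. So this matrix is polynomial, and $\theta=0$ because $\theta$ is reduced. The claim is proved.

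Thus the maximal minors of the symbol of the constant system have no common nonzero root. By the Nullstellensatz and Cramer's rule, for large $n$ every derivative of weight $n$ is a linear combination of derivatives of the equations. By homogeneity, only derivatives of total weight $n$ are needed. Apply the same combinations to the system with variable coefficients. The errors involve only derivatives of weight at most $n$, with coefficients that tend to zero with $\varrho$. Absorbing those of weight $n$, we obtain the lemma.
\end{proof}

\subsection{Continuation of the mixed Green matrix}

For $x\ne y$ put
$$
F(x,y)=G_1(x,y)\quad\text{if }y\in W,\qquad F(x,y)=G_2(x,y)\quad\text{if }x\in W .
$$
By the hypotheses, $F$ is a well defined joint solution. Introduce the inverted coordinates $z=x/|x|^2$ and put
\begin{gather*}
\psi=1-z_3,\qquad K=\{|x|\ge1\},\qquad K_a=K\cap\{\psi\le a\},\\
\Omega=\{\psi<2/5,\ |x|>1/2\}.
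\end{gather*}
On $K$ we have $\psi\ge1-1/|x|\ge0$. The compact sets $K_a$ shrink to $e_3$ as $a\to0$.

We begin with one application of Lemma \ref{cross}. Take
$$
U=\{\psi<1/8\},\qquad V=\{1/6<\psi<1/2\},\qquad V'=\Omega\cap\{\psi>1/5\},
$$
and a ball $B\Subset V'\cap W$. A chain of three-ball inequalities gives an exponent $\theta'>0$ for $(B,V',V)$. Let $A$ be the ball of radius $\frac1{30}-\delta$ about $\frac{29}{30}e_3$, and let $U'$ be the ball of radius $2\delta$ about $e_3$. With the weight $|x-\frac{29}{30}e_3|^{-1}$, the exponent $\theta$ in \eqref{two} tends to one as $\delta\to0$. Fix $\delta$ so that $\theta+\theta'>1$. This choice is independent of small $\varrho$.

Thus $F$ extends to $U'\times V'$ and, in the same way, to $V'\times U'$. The extensions agree with the original $F$, because $U'\cap W$ and $V'\cap W$ are connected. Fix $c_0>0$ with $K_{c_0}\subset U'$. Now $F$ is defined off the diagonal in $\Omega^2\setminus\Sigma$, where
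$$
\Sigma=(\Omega\cap K)^2\setminus\big((U'\times V')\cup(V'\times U')\big).
$$

Let $\gamma\ge1$ be a large constant depending only on $L_0$; it is specified in the proof of Proposition \ref{bound}. Fix an integer $m\ge\max(12\gamma,\ n+k+2)$. For $0<s\le1$ and $0\le t\le c_0/2$ put
$$
w=s\log\big(1+e^{(\psi-t)/s}\big),\qquad r=r_{s,t}=r_0\,w^me^{-\gamma\psi^2},\qquad h=r^{-2}|dz|^2 .
$$
The function $w$ increases with $s$ and tends to $\max(\psi-t,0)$ as $s\to0$. Choose $r_0$ so large that
\begin{equation}\label{big}
r\ge10\quad\text{if }c_0\le\psi\le1,\quad\text{and also if }s=1,\ 0\le\psi\le1 .
\end{equation}

Denote derivatives in $\psi$ by primes. The function $(\log w)'=(1-e^{-w/s})/w$ decreases and is at least $1/(s+w)$. Hence $(\log r)''\le-2\gamma$ everywhere, and $(\log r)'\ge2\gamma$ for $\psi\le1$. For $j\ge1$, the $j$th derivative of $\log\log(1+e^v)$ is $O((1+\max(v,0))^{-j})$. Therefore, uniformly in $s$ and $t$,
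\begin{equation}\label{der}
|(\log r)^{(j)}|\le C_jr^{-j/m}\qquad(j\ge1,\ |\psi|\le2).
\end{equation}
In particular, $r^{1/m}$ is uniformly Lipschitz there. The sectional curvature of $h$ on a plane with Euclidean unit normal $\nu$ in the $z$-space is
$$
r^2\big((1-\nu_3^2)(\log r)''-\nu_3^2\,((\log r)')^2\big).
$$
It is nonpositive everywhere and at most $-2\gamma r^2$ for $\psi\le1$. Since $r$ is bounded, $h$ is a Cartan--Hadamard metric on the $z$-space. Let $\ell=\ell_{s,t}(x,y)$ be its distance function, and let
$$
\mathcal D_{s,t}=\{(x,y)\in\Omega^2:x\ne y\}\setminus\big(\Sigma\cap\{\ell\le1/2\}\big).
$$

\begin{prop}\label{cont}
There is $c_1>0$, independent of $s,t$ and of small $\varrho$, such that $F$ extends to a joint solution on $\mathcal D_{s,t}$ whenever
\begin{equation}\label{hyp}
|j^1R_2|\le c_1r_{s,t}^2\quad\text{on }K_{1/5}.
\end{equation}
\end{prop}

\begin{proof}
We fix $t$ and decrease $s$ from $1$ to the given value; \eqref{hyp} holds along the way. Points of $K$ satisfy $|z|\le1$. So \eqref{big} gives $\ell\le1/5$ on $\Sigma$ for $s=1$, and there is nothing to prove in this case. For any $s$, if $(x,y)\in\Sigma$ and $\ell\ge1/2$, then one of the two points lies in $K_{c_0}\subset U'$ by \eqref{big}. Consequently both lie in $K_{1/5}$, and $\Sigma\cap\{\ell\ge1/2\}$ is compact.

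Moving $x$ away from $y$ along a geodesic, we see that every component of $\mathcal D_{s,t}$ meets $\Omega^2\setminus\Sigma$. Hence extensions are unique, and they pass to increasing unions of these domains. By compactness, it remains to extend $F$ from $\mathcal D_{s,t}$ to a neighborhood of $\Sigma\cap\{\ell=1/2\}$.

Let $(x_*,y_*)$ belong to this set. Let $S$ be the surface formed by the geodesics orthogonal to the segment $[y_*,x_*]$ at its midpoint. Since the curvature is nonpositive, $S$ has no focal points on the segment. Its normal exponential map defines, near the segment, a signed distance $\varphi$ with $|\nabla\varphi|_h=1$ and $\varphi(x_*)=-\varphi(y_*)=1/4$. Put $\phi=\varphi-1/4$ and $\tilde\phi=-\varphi-1/4$. Then
$$
\phi(x)+\tilde\phi(y)\le\ell(x,y)-1/2\quad\text{near }(x_*,y_*).
$$
On each half of the segment, the transversal Hessian $\mathsf H$ of the distance from $S$ satisfies the Riccati equation $\dot{\mathsf H}+\mathsf H^2=-\mathsf R$, $\mathsf H(0)=0$, where $\mathsf R\le0$ is the curvature operator. Thus $\mathsf H\ge0$. By \eqref{der}, on a terminal piece of fixed length the function $r$ is comparable to its value at the endpoint, and $2\gamma r^2\le-\mathsf R\le C$. Comparison for the extreme eigenvalues gives $cr^2\le\mathsf H\le C$ at the endpoint.

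By \eqref{conf}, we have in the Euclidean coordinates $\mathcal H(\phi)>0$ at $x_*$, and
$$
\mathcal H(\tilde\phi)\ge c,\qquad|\nabla\tilde\phi|+|\nabla^2\tilde\phi|\le Cr^{-2}\quad\text{at }y_* .
$$
Since $R_1=0$ and \eqref{hyp} holds, Proposition \ref{ext} applies if $c_1$ is small. The resulting extension agrees with $F$ on the side $\ell>1/2$ near $(x_*,y_*)$.

Near this point, the rest of $\mathcal D_{s,t}$ is covered by some of the sets $\{|x|<1\}$, $\{|y|<1\}$, $\{\psi(x)>1/5\}$, $\{\psi(y)>1/5\}$, on which $F$ is already defined. Each of them is locally connected and meets $\{\ell>1/2\}$, because $\nabla_x\ell\ne0$ and $\nabla_y\ell\ne0$. So the extension agrees with $F$ there too. Finally, cover $\Sigma\cap\{\ell=1/2\}$ by finitely many balls, centered on this set, whose triples carry such extensions. If two of the balls meet, the smaller one lies in the triple of the other and contains points of $\mathcal D_{s,t}$. Hence the extensions agree on overlaps.
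\end{proof}

Put $r_*=r_0e^{-\gamma}(\psi/8)^m$. The definition of $w$ shows that, on $K_{1/5}$,
\begin{equation}\label{low}
r_{s,t}\ge r_*\quad\text{if }\psi\ge2t\ \text{ or }\ s\ge t .
\end{equation}
The tensor $R_2$ vanishes on $W$ and tends to zero in $C^\infty$ with $\varrho$. By Taylor's formula, for small $\varrho$,
\begin{equation}\label{flat}
|j^1R_2|\le c_1r_*^2\quad\text{on }K_{1/5}.
\end{equation}
In particular, $F$ extends to $\mathcal D_{s,0}$ for every $s$.

\subsection{Transfer of solutions}

For $j\le k+2$, let $\mathcal S_j$ be the space of solutions of $L_1u=0$ in $|x|<3$ whose boundary values are those of polynomial solutions of $L_0u=0$ of degree at most $j$. These spaces are nested and contain the constant vectors. For $|y|\le2$, the map
\begin{equation}\label{jet}
\mathcal S_j\ni u\longmapsto\big(\partial^\alpha u(y)\big)_{|\alpha|\le j,\ \alpha_3\le1}
\end{equation}
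is bijective if $L_1=L_0$, and hence also for small $\varrho$. Thus every $j$-jet of a solution at $y$ is the jet of a unique element of $\mathcal S_j$. We now fix $\varrho$. The usual bounds $|\partial^\alpha G_1|\le C_\alpha|x-y|^{-1-|\alpha|}$ will be used without comment.

Let $t_*>0$ be small, and let
$$
Y=\{\psi<2t_*,\ |y|>3/4\},\qquad s,t\le t_* .
$$
From now on $y\in\overline Y$ and $r$ stands for $r(y)$, so that $r\le r_0(3t_*)^m$. Put $\ell_*=r^{-1/100}$. By \eqref{der}, the ball $\{x:\ell(x,y)\le4\ell_*\}$ has Euclidean diameter $O(r^{0.99})$, and $r(x)/r(y)$ is close to one on it. Constants denoted by $C$ do not depend on $s,t,t_*$. Those denoted by $C_*$ may depend on $t_*$, but not on $s,t$.

Assume \eqref{hyp}. Then $F(\cdot,y)$ is defined on the shell $\{\ell>1/2,\ |x-y|\le1/20\}$. The shell is connected and meets $W$, so its values are determined by $G_2$. For a solution $u$ of $L_1u=0$ near $\{\ell(\cdot,y)\le1/2\}$, put
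\begin{equation}\label{T}
Tu(y)=\int F(x,y)^TL_1(\chi u)(x)\,dx .
\end{equation}
Here $\chi$ equals one near this ball and is supported in the domain of $u$ and in $|x-y|<1/20$. By Green's formula, the integral does not depend on $\chi$. Keeping $\chi$ fixed as $y$ varies, we see that $L_2Tu=0$. Moreover, $Tu=u$ on $W$. For $u\in\mathcal S_{k+2}$, the function $Tu$ is smooth on $\overline Y$ and does not depend on $s,t$. Decreasing $t_*$ merely restricts it.

Put $H=F-G_1$. Then $H=0$ for $y\in W$, and $Tu-u$ is given by \eqref{T} with $H$ in place of $F$. On the shells we have
\begin{equation}\label{rep}
H(x,y)^T=\big((T-I)G_1(\cdot,x)\big)(y).
\end{equation}
Indeed, $F$ and the transpose of $(TG_1(\cdot,x))(y)$ are joint solutions on the connected union of the shells, and they agree for $y\in W$.

By \eqref{jet}, there is a unique reduced operator $\Theta$ of order $k$ on $\overline Y$ such that
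$$
\Theta u=Tu-u\qquad(u\in\mathcal S_k).
$$
Its coefficients are smooth, vanish on $W$, and do not depend on $s,t$. A constant vector solves both equations, so $T$ preserves it by unique continuation. Hence $\theta_0=0$. We measure the difference between the two bodies by
$$
J=|j^2(b_2-b_1)|+\sum_\alpha|\theta_\alpha| .
$$

\begin{prop}\label{bound}
For small $t_*$ there is $s_1\in(0,t_*)$ with the following property. If $s,t\le s_1$, condition \eqref{hyp} holds, and $J\le r^{1000}$ on $Y$, then
$$
|Tu(y)-u(y)|\le C_*r^{-2}\sup_{\ell(\cdot,y)<4}|u|\qquad(y\in Y)
$$
for every solution $u$ of $L_1u=0$ in $\{\ell(\cdot,y)<4\}$.
\end{prop}

The proof rests on the following scalar estimate. Put
$$
d=\ell-1,\qquad\mathcal T=\{(x,y):y\in Y,\ 1\le\ell\le2\ell_*\}.
$$

\begin{lem}\label{mult}
Let $t_*$ be small, and let $P=a_{ij}(y)\partial_{y_i}\partial_{y_j}$, where $a$ is symmetric and $|j^1(a-I)|\le r^4$. Let $v$ be smooth on $\mathcal T$ and vanish near $\ell=2\ell_*$ and for $y$ near $\partial Y$. Then, for $q=4,5$ and an absolute constant $C_1$,
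\begin{equation}\label{est}
\gamma\int_{\mathcal T}d^q\ell\Big(|\nabla v|^2+\frac{|v|^2}{r^2d^2}\Big)dx\,dy\le C_1\int_{\mathcal T}d^{q+1}\big(|\Delta_xv|^2+|Pv|^2\big)\,dx\,dy .
\end{equation}
\end{lem}

\begin{proof}
In this proof, norms, derivatives and integrals refer to the product metric $h\oplus h$. The symbol $\perp$ denotes the components orthogonal to $\nabla_x\ell$ and $\nabla_y\ell$. By \eqref{der}, the curvature of $h$ is $O(r^{1.98})$, and its covariant derivative is $O(r^{2.97})$. The Jacobi equation gives $|\Hess\ell|\le C$ and
$$
\Delta_{h,x}\ell=\frac2\ell-\frac\ell3\operatorname{Ric}(\nabla_x\ell,\nabla_x\ell)+O(r^{2.9}),
$$
and the same formula in $y$. Consequently,
\begin{equation}\label{sym}
\Delta_{h,x}\ell-\Delta_{h,y}\ell=O(r^{2.9}),\qquad\operatorname{Scal}(x)-\operatorname{Scal}(y)=O(r^{2.9}).
\end{equation}
By the second variation formula, $\Hess\ell(\xi,\xi)\ge\int_0^\ell(|\dot{\mathsf J}|^2+\gamma r^2|\mathsf J|^2)$, where $\mathsf J$ is the normal Jacobi field with endpoint values $\xi^\perp$. Since $\gamma r^2\ell^2\le1$, the trace inequality on $[0,\ell]$ yields
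\begin{equation}\label{hess}
\Hess\ell(\xi,\xi)\ge\tfrac14\gamma r^2\ell\,|\xi^\perp|^2 .
\end{equation}

Write $h=\hat r^{-2}|dx|^2$, where $\hat r(x)=|x|^2r(x)$, and put $V=(\hat r(x)\hat r(y))^{1/2}v$. By the conformal covariance of the Laplacian,
$$
\tilde\Delta:=\hat r^{5/2}\Delta\,\hat r^{-1/2}=\Delta_h-\tfrac18\operatorname{Scal}.
$$
Put $\tilde P=\hat r^{5/2}P\,\hat r^{-1/2}$ and $f=|\tilde\Delta_xV|+|\tilde PV|$. Choose the scalar function $\vartheta=1+O(r^4)$ so that the principal tensor $\mathsf G$ of $\tilde\Delta_x-\vartheta\tilde P$ satisfies $\mathsf G(\nabla\ell,\nabla\ell)=0$. This tensor differs from the parallel tensor $h^{-1}\oplus(-h^{-1})$ by $O(r^4)$ in $C^1$. Put $X=\mathsf G\nabla\ell$. By \eqref{sym},
$$
X\ell=0,\quad\dv X=O(r^{2.9}),\quad|\dv(\mathsf G\nabla V)|\le2f+Cr^{2.9}(|\nabla V|+|V|).
$$

Multiply $-\dv(\mathsf G\nabla V)$ by $d^qXV$ and integrate by parts. There are no boundary terms. The resulting integrand is
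$$
qd^{q-1}(XV)^2+d^q\Big(\Hess\ell(\mathsf G\nabla V,\mathsf G\nabla V)+\tfrac12X\big(\mathsf G(\nabla V,\nabla V)\big)+O(r^4)|\nabla V|^2\Big).
$$
Integrate the term containing $X(\mathsf G(\nabla V,\nabla V))$ by parts once more. Using \eqref{hess} and Cauchy's inequality, we get
\begin{multline}\label{tan}
\int\big(d^{q-1}(XV)^2+\gamma r^2d^q\ell\,|\nabla^\perp V|^2\big)\\
\le C'\int d^{q+1}f^2+C\int r^{2.9}d^q\big(|\nabla V|^2+V^2\big).
\end{multline}
Here and below $C'$ is absolute.

Next fix $y$, and put $V_\ell=\langle\nabla_x\ell,\nabla_xV\rangle$ and $\Phi=d^{q+1}\ell$. Integration by parts in $x$ gives
\begin{multline*}
-\int\Phi V_\ell\,\Delta_{h,x}V=\int\Big(\Phi'V_\ell^2+\Phi\Hess_x\ell(\nabla_xV,\nabla_xV)\\
-\tfrac12(\Phi'+\Phi\Delta_{h,x}\ell)|\nabla_xV|^2\Big),
\end{multline*}
where $\Phi'$ is the derivative in $\ell$. We have $\Hess_x\ell\ge0$, $5d^q\ell\le\Phi'\le7d^q\ell$, and $0\le\Phi\Delta_{h,x}\ell\le3d^q\ell$. Also $\dv_x(d^{q-1}\ell\,\nabla_x\ell)\ge(q-1)d^{q-2}\ell$, which gives Hardy's inequality. Together these yield
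$$
\int d^q\ell\big(V_\ell^2+d^{-2}V^2\big)\le C'\int d^q\ell\big(|\nabla^\perp V|^2+d^2|\Delta_{h,x}V|^2\big).
$$
Here $|\Delta_{h,x}V|\le f+Cr^{1.98}|V|$, and the last term is absorbed because $d\le2r^{-1/100}$. Multiply by $\gamma r^2$, integrate in $y$, and use \eqref{tan}. The remaining component of $\nabla V$, the one along $\nabla_y\ell$, equals $V_\ell-XV+O(r^4)|\nabla V|$. Since $\gamma r^2\ell d\le1$, we obtain
$$
\gamma\int r^2d^q\ell\big(|\nabla V|^2+d^{-2}V^2\big)\le C'\int d^{q+1}f^2 ,
$$
the last integral in \eqref{tan} being absorbed for small $t_*$. The volume element is comparable to $r^{-6}dx\,dy$, and $f$ is comparable to $r^3(|\Delta_xv|+|Pv|)$. Returning to $v$ and to Euclidean norms, we get \eqref{est}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
Choose $s_1$ so small that $0.9\le r_{s,t}/r_{s_1,0}\le1$ for $s,t\le s_1$ and $t_*/4\le\psi\le1$. If $y\in\overline Y\cap K$ and $\psi(y)\ge t_*/2$, then $\ell_{s,t}\ge1$ implies $\ell_{s_1,0}\ge3/4$. Such pairs, with $|x-y|\le1/20$, lie in a fixed compact subset of $\mathcal D_{s_1,0}$. Since $H=0$ for $y\in W$, we obtain
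\begin{equation}\label{deep}
|j^3H|\le C_*\qquad(y\in Y\setminus K_{t_*/2},\ 1\le\ell\le4\ell_*).
\end{equation}

Put $v=(H,\dv_xH)$ and $p=\dv_yv$. In $x$, the columns of $H$ and the vector $\dv_yH$ are annihilated by $L_1$. In $y$ we have $L_2H=-(L_2-L_1)G_1$. This source and the derivatives of it that occur below are $O(r^{995})$, since $J\le r^{1000}$. Let $\chi=\chi_1(y)\chi_2(\ell/\ell_*)$, where $\chi_1\in C_0^\infty(Y)$ equals one near $K_{t_*}$, while $\chi_2=1$ on $[0,1]$ and $\chi_2=0$ on $[3/2,\infty)$. Put $\hat v=\chi v$ and $\hat p=\chi p$. With $P,Q$ associated with $L_2$ in $y$, inequalities \eqref{red} give
\begin{equation}\label{cut}
\begin{aligned}
|\Delta_x\hat v|+|\Delta_x\hat p|+|P\hat v|&\le C_2\big(|\nabla\hat v|+|\nabla\hat p|\big)+\mathcal R,\\
|Q\hat p|&\le C_2\big(|\nabla\hat v|+|\nabla\hat p|\big)+Cr^{1000}|\nabla_y^2\hat v|+\mathcal R,
\end{aligned}
\end{equation}
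where $C_2$ depends only on $L_0$. The remainder $\mathcal R$ vanishes for $y\in W$, and $\mathcal R\le C_*$ for $\psi(y)>t_*/2$ by \eqref{deep}. For $y\in K_{t_*/2}$,
$$
\mathcal R\le Cr^{995}+Cr^{-2}|j^3H|\,\mathbf 1_{\{\ell_*\le\ell\le2\ell_*\}} .
$$

Apply \eqref{est} to $\hat v$ with $q=4$ and with $q=5$. Apply it to $\hat p$ with $q=5$ and with $Q$ in place of $P$. Add the three inequalities. Since $d\le\ell$, the first order terms in \eqref{cut} are absorbed if $\gamma$ is a large multiple of $C_1C_2^2$. This is our choice of $\gamma$. The second order term is absorbed for small $t_*$, thanks to the inequality with $q=4$. Indeed, interior estimates in $y$ on balls of radius $cr\min(d,1)$ give
$$
\int d^6r^{2000}|\nabla_y^2\hat v|^2\le C\int r^{1997}\big(d^4|\nabla\hat v|^2+d^5|P\hat v|^2\big).
$$
Let $\mathcal M(y)$ be the norm of $H(\cdot,y)$ in $L^2(\{2\le\ell\le3\})$, and let $\mathcal I=\int_{K_{t_*}}\mathcal M^2dy$. We have shown that $\mathcal I\le C\int_{\mathcal T}r^{-1}\mathcal R^2$. By interior estimates in both variables on balls of radius $cr$,
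\begin{equation}\label{I}
\mathcal I\le C_*+C\int_{K_{t_*}}r^{-11}\int_{\ell_*/2\le\ell\le3\ell_*}|H|^2\,dx\,dy .
\end{equation}

To estimate the last integral, take in \eqref{T} a cutoff that varies only where $9/4\le\ell\le11/4$. This gives
\begin{equation}\label{fun}
|Tu(y)-u(y)|\le Cr^{-1/2}\mathcal M(y)\sup_{\ell<4}|u| .
\end{equation}
Let $\ell_*/2\le\ell(x,y)\le3\ell_*$, and let $u$ be a column of $G_1(\cdot,x)$. Let $u_0\in\mathcal S_{800}$ have the same $800$-jet at $y$. Its norm is $O((r\ell_*)^{-801})$, so
$$
|Tu_0(y)-u_0(y)|=|\Theta u_0(y)|\le Cr^{199}.
$$
By Taylor's formula, $|u-u_0|\le Cr^{801}(r\ell_*)^{-802}\le Cr^7$ on $\{\ell(\cdot,y)<4\}$. Hence \eqref{rep} and \eqref{fun} give
$$
|H(x,y)|\le Cr^6(1+\mathcal M(y)).
$$
Now \eqref{I} becomes $\mathcal I\le C_*+C\,\mathcal I\sup_Yr$. Since $\mathcal I$ is finite, $\mathcal I\le C_*$ for small $t_*$.

Interior estimates and \eqref{deep} now give $|H|\le C_*r^{-3}$ for $y\in Y$ and $9/4\le\ell\le11/4$. Inserting this into the formula for $Tu-u$ proves the proposition.
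\end{proof}

\subsection{Proof of Proposition \ref{loc}}

We first show that the hypotheses of Proposition \ref{bound} imply
\begin{equation}\label{gain}
J\le C_*r^{1001}\quad\text{on }K_{t_*}.
\end{equation}
For $u$ in a fixed basis of $\mathcal S_{k+2}$, put $e_u=Tu-u-\Theta u$. These functions are smooth and independent of $s,t$. Given $y\in Y$, take $u_0\in\mathcal S_k$ with the same $k$-jet at $y$ as $u$. Then $e_u(y)=((T-I)(u-u_0))(y)$, and Proposition \ref{bound} gives $|e_u|\le C_*r^{k-1}$ on $Y$.

By \eqref{der}, $r$ changes by a bounded factor on balls of radius $cr^{1/m}$. The interpolation inequality on such a ball gives, for $y\in K_{t_*}$ and $|\beta|\le m$,
$$
|\partial^\beta e_u(y)|\le C_*r^{-|\beta|/m}\big(r^{k-1}+r^{k}\|e_u\|_{C^{mk}}\big)\le C_*r^{k-2}.
$$
Since $L_2Tu=0$ and $L_1u=0$, we have
$$
(L_2\Theta+L_{b_2-b_1})u=-L_2e_u .
$$
Thus $(\Theta,b_2-b_1)$ solves \eqref{sys}. By \eqref{jet} with $j=k+2$, the $g_\alpha$ are linear combinations of the $L_2e_u$ with fixed smooth coefficients. As $m\ge n+k+2$, we get $|j^{n+k}g|\le C_*r^{k-2}$. Lemma \ref{ft} now yields
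$$
|\nabla\Xi|\le C|\Xi|+C_*r^{1001}\quad\text{on }K_{t_*}.
$$
The vector $\Xi$ vanishes at $y/|y|\in\partial W$, and both $\psi$ and $r$ increase along the segment from $y/|y|$ to $y\in K_{t_*}$. Since $J\le C|\Xi|$, Gronwall's inequality proves \eqref{gain}.

The functions entering $J$ are smooth and vanish on $W$. We may therefore fix $t_*$ so small that, in addition to the previous requirements, $J\le r_*^{1000}$ on $K_{2t_*}$ and $r^{998}\le c_1$ on $Y$. Take $0<t\le s_1/2$, and let $s_0$ be the infimum of those $s\in(0,t]$ for which
\begin{equation}\label{contact}
J\le r_{s,t}^{1000}\quad\text{on }K_{2t}.
\end{equation}
The value $s=t$ has this property by \eqref{low}.

Suppose that $s_0>0$. For $s=s_0$, inequality \eqref{contact} holds, with equality at some point of $K_{2t}$. Together with \eqref{low} and \eqref{flat}, it implies all the hypotheses of Proposition \ref{bound}. At the point of equality, \eqref{gain} gives
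$$
1\le C_*r\le C_*r_0(2t)^m .
$$
Since $C_*$ does not depend on $t$, this is false for small $t$. For such $t$ we have $s_0=0$. Letting $s\to0$ in \eqref{contact}, we find that $J=0$ on $K_t$. Hence $b_1=b_2$ on $W\cup K_t$, which is a neighborhood of $e_3$. \hfill$\Box$

\end{document}
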